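\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\title{On Aubert--Zelevinsky duality over a commutative ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Cusp}{Cusp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\crk}{crk}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}

\numberwithin{equation}{section}
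\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}

\begin{document}

\begin{abstract}
We consider the Aubert complex of a reductive $p$-adic group, with coefficients in any commutative ring in which $p$ is invertible. We prove that it defines an autoequivalence of the bounded derived category of all smooth representations, and that this equivalence is perverse with respect to cuspidal depth. This is the $p$-adic counterpart of theorems of Cabanes--Rickard and Chuang--Rouquier on Alvis--Curtis duality. We also prove that the exact functor induced on each layer of the filtration has square isomorphic to the identity. This lifts Vign\'eras' duality on irreducible modular representations to an involution of abelian categories.

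\smallskip\noindent
{\bf Keywords.} $p$-adic groups, modular representations, Aubert duality, perverse equivalences
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Set-up}
Let $F$ be a non-archimedean local field whose residue field has characteristic $p$ and $q$ elements, and let $G$ be the group of $F$-points of a connected reductive group. Fix a commutative ring $R$ in which $p$ is invertible, and let $\Rep(G)$ be the category of smooth $R[G]$-modules. For a parabolic subgroup $P$ we write $i_P$ for parabolic induction, $r_P$ for the Jacquet functor, and $\crk P$ for the corank. The \emph{Aubert complex} of $V\in\Rep(G)$ is
\[
\sA(V)=\Big(V\longrightarrow\bigoplus_{\crk P=1}i_Pr_PV\longrightarrow\bigoplus_{\crk P=2}i_Pr_PV\longrightarrow\cdots\Big),
\]
where $V$ is in degree zero and the sums run over conjugacy classes.

\begin{Question}\label{quest}
Is $\sA$ an autoequivalence of $D^b(\Rep(G))$? In what sense is it an involution?
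\end{Question}

For complex coefficients this is a classical subject. Aubert \cite{Aub} proved that if $\pi$ is irreducible, then $\sA(\pi)$ is a shift of an irreducible representation. This gives an involution which generalises that of Zelevinsky \cite{Ze}. Schneider--Stuhler \cite{SS} and Bernstein--Bezrukavnikov--Kazhdan \cite{BBK} identified $\sA$ in terms of homological duality, and the latter deduce that it is an equivalence. Recently Cheng and Kaletha \cite{CK} extended the theory to complex representations of finite length of disconnected groups.

\subsection{Modular representations}
Over $\mathbb C$, the Bernstein decomposition separates cuspidal representations from induced ones. For other coefficients there is no such separation, and $\sA$ does not preserve irreducibility.

\begin{Example}\label{ex:GL2}
Let $G=\mathrm{GL}_2(F)$ and $R=\overline{\mathbb F}_\ell$, where $\ell$ is an odd prime dividing $q+1$. Then $\sA(\mathbf 1)$ is the Steinberg representation, placed in degree one. It has length two, with a cuspidal subrepresentation and quotient $|\det|$.
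\end{Example}

The main result known in this setting is due to Vign\'eras \cite[Theorem 4.6]{V2}. Suppose that $R$ is an algebraically closed field and that $G$ has discrete cocompact subgroups. She showed that for irreducible $\pi$, the class of $\sA(\pi)$ in the Grothendieck group has exactly one irreducible term with the same cuspidal support as $\pi$. She also characterised this term as the unique irreducible quotient of a cohomology group. M\'inguez and S\'echerre \cite{MS} gave another proof for inner forms of $\mathrm{GL}_n$, using types.

For finite reductive groups more is known. Cabanes and Rickard \cite{CaR} proved Brou\'e's conjecture that the analogous complex is a derived equivalence whenever $p$ is invertible. Chuang and Rouquier \cite{ChR} showed that this equivalence is perverse (see also \cite[Proposition 2.2]{DJ}).

\subsection{Main results}
We answer Question \ref{quest} for every $G$ and every $R$.

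\begin{Definition}
Let $\cC_d\subseteq\Rep(G)$ be the Serre subcategory of those $V$ such that $r_PV=0$ whenever $\crk P>d$. The \emph{cuspidal depth} $d(V)$ is the least $d$ with $V\in\cC_d$. The $d$-th \emph{layer} is the Serre quotient $\cS_d=\cC_d/\cC_{d-1}$.
\end{Definition}

Thus $\cC_{-1}=0$, the category $\cC_0$ consists of the cuspidal representations, and $\cC_d=\Rep(G)$ for large $d$. Cuspidal depth is unrelated to Moy--Prasad depth.

\begin{Theorem}\label{thm:1}
The functor $\sA$ is an autoequivalence of $D^b(\Rep(G))$. It is perverse with respect to the filtration $(\cC_d)$, with perversity $d\mapsto-d$.
\end{Theorem}

In particular $\sD=H^d\circ\sA$ induces an exact autoequivalence of $\cS_d$.

\begin{Theorem}\label{thm:2}
For every $d$ there is an isomorphism of functors $\sD^2\cong\mathrm{Id}$ on $\cS_d$.
\end{Theorem}

No finiteness condition is imposed on $R$ or on the representations. So both theorems apply to lattices, to families and to projective modules. Passing to simple objects recovers the duality of Vign\'eras, now for all $G$ and $R$ (Corollary \ref{cor:irr}). Over $\mathbb C$, Theorem \ref{thm:2} says that Aubert duality is an involution as a functor on all smooth representations (Corollary \ref{cor:C}).

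The passage to layers cannot be avoided. In situations like Example \ref{ex:GL2}, no positive power of $\sA$ takes all irreducible representations to shifts of irreducible ones (Corollary \ref{cor:criterion}). We do not treat the comparison of $\sA$ with homological duality.

\subsection{Methodology}
We prove Theorem \ref{thm:2} first. Aubert's calculation of the Jacquet modules of $\sA(V)$ gives an isomorphism $r_{\bar P}\cong r_P\sD$ on $\cC_d$, where $\crk P=d$ and $\bar P$ is opposite to $P$. On cuspidal representations there is also a natural map $i_{\bar P}\to\sD i_P$. The problem is to compare the two.

Together they give a natural transformation $r_{P'}i_{\bar P}\to r_{\bar P'}i_P$. Both functors are filtered by the geometric lemma, and we show that such a transformation is determined by its effect on the graded pieces. Here the pieces are separated by the split centre of the Levi subgroup, as in the algebraic construction of intertwining operators \cite{Wal}. We then compute the effect on each piece by moving a cochain across the walls of a hyperplane arrangement. It is an orientation sign, and these signs cancel in $\sD^2$. For complex representations, related compatibilities between Aubert duality and intertwining operators were studied by Ban \cite{Ban}.

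Theorem \ref{thm:1} follows from Theorem \ref{thm:2} by d\'evissage. This step uses the second adjointness theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM}.

\subsection{Organisation of paper}
Section \ref{sec:2} fixes notation and computes the Jacquet modules of the Aubert complex. Theorem \ref{thm:2} is proved in Section \ref{sec:3}, and Theorem \ref{thm:1} in Section \ref{sec:4}. Section \ref{sec:5} contains applications.

\section{Parabolic subgroups and the Aubert complex}\label{sec:2}

Until Section \ref{sec:sqrt} we assume that $R$ contains a square root of $q$, and we use normalised functors $i_P$ and $r_P$. They are exact, and $r_P$ is left adjoint to $i_P$. Our general reference is \cite{V1}.

\subsection{Basic objects}
Fix a maximal split torus $S$, with Weyl group $W$, and put $\fa=X_*(S)\otimes\mathbb R$. A parabolic subgroup is \emph{semistandard} if it contains $S$. These are the groups $P(x)$, $x\in\fa$, whose roots are the $\alpha$ with $\alpha(x)\ge0$. For such a group we write $P=M_PN_P$ with $S\subseteq M_P$, and $\bar P=M_P\bar N_P$ for its opposite. We abbreviate $P=MN$ and $P'=M'N'$.

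Let $A_M$ be the split centre of $M$, and $\fa_M\subseteq\fa$ the corresponding subspace. The parabolic subgroups containing $M$ are the faces of the arrangement of root hyperplanes in $\fa_M/\fa_G$. This arrangement is simplicial, of dimension $\crk P$. Its chambers form the set $\cP(M)$ of parabolic subgroups with Levi factor $M$.

For $P=P(x)$ and $Q=P(y)$, set $Q*P=P(y+tx)$ with $t>0$ small. This is the group $(P\cap Q)N_Q$. Looking at roots, we see that $Q*P$ is determined by $P$ and $P\cap Q$, and that
\begin{equation}\label{eq:proj}
P\cap(Q*P)=P\cap Q,\qquad N_{Q*P}=N_Q(N\cap Q),\qquad M_{Q*P}=M\cap M_Q.
\end{equation}

Let $\cX$ be the compact space of all parabolic subgroups of $G$. We write $g\cdot Q$ for $gQg^{-1}$. For $P,Q\in\cX$ define
\[
m(P,Q)=\dim N_P-\dim(N_P\cap Q).
\]
This function is $G$-invariant and lower semicontinuous on $\cX\times\cX$. Every pair is conjugate to a semistandard pair, and
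\begin{equation}\label{eq:m}
m(P(x),P(y))=\sum_{\alpha(x)>0>\alpha(y)}\dim\fg_\alpha .
\end{equation}
If $Q\supseteq M$, then the orbit $P\cdot Q=N\cdot Q$ has dimension $m(P,Q)$. It is closed in the corresponding level set of $m(P,-)$, since its boundary consists of $N$-orbits of smaller dimension. Distinct groups $Q\supseteq M$ lie in distinct $N$-orbits.

Let $K_0$ be the stabiliser of a special point in the apartment of $S$ in the extended building. For each $w\in W$ choose a representative $\dot w\in K_0$. The letter $K$ always denotes a Moy--Prasad subgroup of positive depth at this point \cite{MP}. These groups are normal in $K_0$ and form a basis of neighbourhoods of $1$. They have Iwahori factorisations with respect to all semistandard parabolic subgroups.

Let $U$ be an intersection of groups $N_P$ with $P$ semistandard. We normalise its Haar measure by $\vol(K_0\cap U)=1$. Both $K_0\cap U$ and $K\cap U$ are products of their intersections with the root subgroups, and $\dot s_\alpha$ exchanges the root subgroups of $\pm\alpha$. Hence $\vol(K\cap U)$ is a power of $p$ which depends only on the roots of $U$ up to sign. In particular, $\vol(K\cap N_P)$ is the same for all $P\in\cP(M)$.

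\subsection{The geometric lemma}
We realise $i_P\sigma$ on smooth functions $f:G\to\sigma$ with $f(gmn)=\delta_P(m)^{-1/2}\sigma(m)^{-1}f(g)$. The support of $f$ is regarded as a subset of $G/P\subseteq\cX$.

We use the geometric lemma in the following form; see \cite[Section 5]{BZ} and \cite[II.2]{V1}. Let $\cF$ be a $P$-equivariant sheaf on a locally closed $P$-stable set $Y\subseteq\cX$. Then $\Gamma_c(Y,\cF)_N$ has a finite filtration indexed by the $P$-orbits in $Y$, in which open subsets give subobjects. The orbit of a semistandard $Q$ contributes
\begin{equation}\label{eq:geom}
\Gamma_c(P\cdot Q,\cF)_N\cong\Ind_{M\cap Q}^M\big((\cF_Q)_{N\cap Q}\otimes\chi\big).
\end{equation}
The isomorphism is integration over $N/(N\cap Q)$, and the character $\chi$ depends only on $P$ and $P\cap Q$.

Let $\Cusp(M)$ be the category of all smooth representations of $M$ whose proper Jacquet modules vanish. Let $\cJ_d$ be the class of representations $i_P\sigma$ with $\crk P=d$ and $\sigma\in\Cusp(M)$.

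\begin{Lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item For $P,P'\in\cP(M)$, the functor $i_Pr_{P'}$ preserves each $\cC_d$.
\item If $Y\in\cJ_d$, then $Y\in\cC_d$, and each $i_Qr_QY$ has a finite filtration by objects of $\cJ_d$.
\item Each $V\in\cC_d$ maps to a finite sum of objects of $\cJ_d$, with kernel in $\cC_{d-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The graded pieces of $r_Qi_P\tau$ are induced from conjugates of Jacquet modules of $\tau$. The Levi subgroups which occur have the form $M\cap M_{Q'}$, with $Q'$ conjugate to $Q$. This gives (1) and (2).

For (3), take the unit $V\to\bigoplus i_Pr_PV$, summed over the semistandard $P$ of corank $d$. Each $r_PV$ is cuspidal. The map becomes injective after applying any of these $r_P$, so its kernel lies in $\cC_{d-1}$.
\end{proof}

Suppose that $P$ and $P'$ have the same corank. Let $W(M,M')$ be a set of representatives for $\{w\in W\mid w\cdot M=M'\}/W_M$, containing $1$ if $M=M'$. For $w$ in this set, let $\sigma^w$ be the representation $m'\mapsto\sigma(\dot w^{-1}m'\dot w)$ of $M'$. Filter $r_{P'}i_P\sigma$ by the images of the spaces of functions supported on $\{m(P',-)\ge j\}$. For $\sigma\in\Cusp(M)$, only the orbits of the groups $w\cdot P$ contribute, and
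\begin{equation}\label{eq:gr}
\mathrm{gr}^j(r_{P'}i_P\sigma)=\bigoplus_{\substack{w\in W(M,M')\\ m(P',\,w\cdot P)=j}}\sigma^w .
\end{equation}
The $w$-component of a function $f$ is the integral of $f(n\dot w)$ over $n\in N'\cap\bar N_{w\cdot P}$. In particular the open orbit gives a natural embedding
\[
\eta_P:\sigma\longrightarrow r_{\bar P}i_P\sigma .
\]
It sends $s$ to the class of any $f$ supported on $\bar N\cdot P$ with $\int_{\bar N}f=s$.

\subsection{The Aubert complex}
For $V\in\Rep(G)$, let $\cV$ be the sheaf on $\cX$ with stalks $V_{N_Q}$ whose sections are locally given by vectors of $V$. Its sections over the conjugacy class of $Q$ are identified with $i_Qr_QV$, by sending $\phi$ to the function $g\mapsto g^{-1}\phi(g\cdot Q)$. So $\sA^k(V)$ is the space of sections over the parabolic subgroups of corank $k$. The differential is
\[
(\partial\phi)(Q')=\sum_{Q\supset Q'}[Q':Q]\,\phi(Q),
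\]
summed over those $Q$ with $\crk Q=\crk Q'-1$. Here $[Q':Q]=\pm1$ is the incidence number in the spherical building. Its vertices are ordered by type, and $G$ is the empty simplex. We write $\sA_M$ for the Aubert complex of $M$.

The following cancellation argument is that of \cite{Aub} and, for finite groups, of \cite{CaR}. We include it because we need the explicit map over $R$.

\begin{Proposition}\label{prop:jacquet}
If $\crk P=d$, there is a natural quasi-isomorphism
\[
\sA_M(r_{\bar P}V)[-d]\longrightarrow r_P\sA(V).
\]
\end{Proposition}

\begin{proof}
Let $\cU=\{Q\in\cX\mid N\cap Q=1\}$. This set is open, and the action map identifies it with $N\times\{Q\subseteq\bar P\}$. The second factor is the space of parabolic subgroups of $M$. A parabolic subgroup contained in a member of $\cU$ is again in $\cU$, so the sections supported on $\cU$ form a subcomplex. Integration over $N$ identifies its Jacquet module with $\sA_M(r_{\bar P}V)[-d]$, after changing signs on some summands of degree greater than $d$.

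It remains to show that the complex of sections on $\cX\setminus\cU$ has acyclic $N$-coinvariants. The function $Q\mapsto\dim(P\cdot Q)$ is lower semicontinuous, and does not decrease when $Q$ shrinks. It therefore filters this complex. Each level set is a finite union of $P$-orbits, each open and closed in it. In the associated graded complex, the only terms of $\partial$ which survive are those with $P\cap Q'=P\cap Q$, that is, with $Q'*P=Q*P$.

So the graded complex is a direct sum, indexed by the $P$-orbits of semistandard groups $Q_0\not\subseteq\bar P$ with $Q_0*P=Q_0$. The summand for $Q_0$ has one term $\Gamma_c(P\cdot Q,\cV)$ for each $Q\supseteq Q_0$ with $Q*P=Q_0$. By \eqref{eq:proj} and \eqref{eq:geom}, all these terms have the same $N$-coinvariants, and the components of $\partial$ between them become $\pm\mathrm{id}$.

Write $P=P(x)$. Then $x\in\fa_{M_{Q_0}}$, since $M_{Q_0}\subseteq M$. A group $Q\supseteq Q_0$ is determined by the set of simple roots of $A_{M_{Q_0}}$ in $Q_0$ which vanish on its face. We have $Q*P=Q_0$ exactly when all the roots in this set are positive on $x$. Some simple root is positive on $x$, because $Q_0\not\subseteq\bar P$. Hence the summand is the total complex of a cube of isomorphisms of positive dimension, and it is acyclic.
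\end{proof}

Let $\cT_d\subseteq D^b(\Rep(G))$ consist of the complexes with cohomology in $\cC_d$. By Lemma \ref{lem:basic}(1) it is preserved by $\sA$. If $X\in\cT_d$ and $\crk P=d$, then $r_{\bar P}X$ has cuspidal cohomology, so the projection $\sA_M(r_{\bar P}X)\to r_{\bar P}X$ is a quasi-isomorphism. We obtain a natural isomorphism
\begin{equation}\label{eq:top}
r_P\sA(X)\cong r_{\bar P}X[-d]\qquad(X\in\cT_d,\ \crk P=d).
\end{equation}

For $V\in\cC_d$ the complex $\sA(V)$ vanishes above degree $d$. We set $\sD V=H^d(\sA(V))$, which is a quotient of $\sA^d(V)$.

\begin{Corollary}\label{cor:top}
Let $V\in\cC_d$. Then $H^k(\sA(V))\in\cC_{d-1}$ for $k\ne d$. If $\crk P=d$, the composition
\[
\beta_P:\ r_{\bar P}V\xrightarrow{\ \eta_{\bar P}\ }r_Pi_{\bar P}r_{\bar P}V\subseteq r_P\sA^d(V)\longrightarrow r_P\sD V
\]
is an isomorphism. The functor $\sD$ induces an exact endofunctor of $\cS_d$.
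\end{Corollary}

\begin{proof}
The first two statements follow from \eqref{eq:top} and the description of the map in Proposition \ref{prop:jacquet}. The functors $r_P$ with $\crk P=d$ descend to $\cS_d$, where they are exact and jointly faithful. So $\sD:\cC_d\to\cS_d$ is exact. It also kills $\cC_{d-1}$, which proves the last statement.
\end{proof}

\section{The square of the duality}\label{sec:3}

In this section we prove Theorem \ref{thm:2}. For $d=0$ the functor $\sD$ is the identity, so we fix $d\ge1$. Throughout, $P$ and $P'$ are semistandard of corank $d$.

For $\sigma\in\Cusp(M)$ define
\[
\gamma_P:\ i_{\bar P}\sigma\xrightarrow{\ i_{\bar P}(\eta_P)\ }i_{\bar P}r_{\bar P}i_P\sigma\subseteq\sA^d(i_P\sigma)\longrightarrow\sD i_P\sigma .
\]
Since $\beta_{P'}$ is invertible, there is a unique natural transformation $\psi_{P',P}:r_{P'}i_{\bar P}\to r_{\bar P'}i_P$ of functors on $\Cusp(M)$ with
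\begin{equation}\label{eq:psi}
r_{P'}(\gamma_P)=\beta_{P'}\circ\psi_{P',P}.
\end{equation}

\subsection{Diagonal entries}
Let $M^\circ\subseteq M$ be the subgroup generated by the compact subgroups, so that $M/M^\circ$ is a lattice. Any $\sigma\in\Cusp(M)$ is a quotient of $\tilde\sigma=\sigma\otimes R[M/M^\circ]$, which is also cuspidal. If $z\in A_M\setminus M^\circ$, then $1-z$ is injective on $\tilde\sigma$.

\begin{Lemma}\label{lem:rigid}
Let $w\ne w'$ in $W(M,M')$. Every natural transformation $t:\sigma^w\to\sigma^{w'}$ of functors on $\Cusp(M)$ is zero.
\end{Lemma}

\begin{proof}
The pointwise stabiliser of $\fa_M$ in $W$ is $W_M$. So there is $a\in A_{M'}$ such that $a_1=\dot w^{-1}a\dot w$ and $a_2=\dot w'^{-1}a\dot w'$ have different images in $M/M^\circ$. Equivariance gives $t\,\sigma(a_1)=\sigma(a_2)\,t$. Since $\sigma(a_1)$ is an automorphism of $\sigma$, naturality gives $t\,\sigma(a_1)=\sigma(a_1)\,t$. Thus $a_1^{-1}a_2$ fixes the image of $t$. It follows that $t$ vanishes on $\tilde\sigma$, and hence on its quotient $\sigma$.
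\end{proof}

By \eqref{eq:m} we have $m(P',w\cdot\bar P)=m(\bar P',w\cdot P)$. So the source and target of $\psi_{P',P}$ have the same graded pieces \eqref{eq:gr}, and each $w$ occurs once.

Let $\theta$ be any natural transformation between two of these functors with the same graded pieces. By Lemma \ref{lem:rigid}, $\theta$ preserves the filtrations and acts diagonally on the pieces. We call the resulting endomorphisms $\theta_w$ of $\sigma\mapsto\sigma^w$ its \emph{diagonal entries}. They multiply under composition.

The diagonal entries determine $\theta$. Indeed, suppose they are all zero and that $\theta$ vanishes on step $j+1$ of the filtration. Then $\theta$ maps $\mathrm{gr}^j$ of the source into step $j+1$ of the target. This map is zero by the lemma, and we conclude by descending induction.

\subsection{Crossing a wall}
The proper parabolic subgroups containing $M$ triangulate a sphere of dimension $d-1$. A fundamental class of this sphere, in reduced homology, is a function $o:\cP(M)\to\{\pm1\}$ such that
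\begin{equation}\label{eq:o}
o(Q_1)[Q_1:Q]+o(Q_2)[Q_2:Q]=0
\end{equation}
whenever $Q_1,Q_2$ are the two chambers adjacent to a wall $Q$. Fix such a function for each $M$. It is unique up to sign, so
\[
\varepsilon(P)=o(P)\,o(\bar P)
\]
is independent of the choice, and $\varepsilon(w\cdot P)=\varepsilon(P)$ for all $w\in W$.

\begin{Proposition}\label{prop:sign}
The diagonal entry of $\psi_{P',P}$ at $w$ is the scalar $o(\bar P')\,o(w\cdot\bar P)$.
\end{Proposition}

We need a geometric preparation. Let $P,P'\in\cP(M)$, and choose generic points $x,x'\in\fa_M$ in their chambers. The segment from $-x'$ to $-x$ runs from $\bar P'$ to $\bar P$, meeting only chambers and walls. Let $Q=P(y)$ be a wall which it crosses at the point $y$. The hyperplane of $Q$ separates $x$ from $x'$. Hence the chambers adjacent to $Q$ are $Q*P$ and $Q*P'$, and $N'\cap M_Q=\bar N\cap M_Q$.

Let $Z$ be the compact open set of parabolic subgroups of corank $d$ which are contained in a member of $K\cdot Q$.

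\begin{Lemma}\label{lem:wall}
The following holds for all sufficiently small $K$. Let $n\in N'$ and $Q_1\in\cP(M)$. Suppose that $n\cdot Q_1\in Z$ and that $nN_{Q_1}\cdot P$ meets $K\cdot P$. Then
\[
n\cdot Q_1\in K\cdot(Q*P)\ \cup\ K\cdot(Q*P').
\]
\end{Lemma}

\begin{proof}
Let $Q_2=P(y_2)$ be the conjugate of $Q$ which contains $Q_1$, so that $n\cdot Q_2\in K\cdot Q$. We first show that $Q_2=Q$.

By \eqref{eq:m}, the sum $m(P',Q_2)+m(P,Q_2)$ counts roots with $\alpha(y_2)<0$. Each is counted once for each of $x,x'$ on which it is positive. Therefore
\[
m(P',Q_2)+m(P,Q_2)\le\dim N_Q+\dim(N\cap N').
\]
Equality holds with $Q$ in place of $Q_2$, because every root which is positive on both $x$ and $x'$ is negative on $y$.

Now choose $P''\in nN_{Q_1}\cdot P\cap K\cdot P$. Since $N_{Q_1}\subseteq Q_2$, semicontinuity gives, for small $K$,
\begin{align*}
m(P',Q_2)&=m(P',n\cdot Q_2)\ge m(P',Q),\\
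m(P,Q_2)&=m(P'',n\cdot Q_2)\ge m(P,Q).
\end{align*}
Both must be equalities. So $N'\cdot Q_2$ is a closed orbit in the level set of $m(P',-)$ through $Q$, and it meets $K\cdot Q$. There are only finitely many possibilities for $Q_2$, so for small $K$ this forces $Q_2=Q$. In particular $Q_1$ is $Q*P$ or $Q*P'$.

Write $n=n_1n_2n_3$ with $n_1\in N'\cap\bar N_Q$, $n_2\in N'\cap M_Q$ and $n_3\in N'\cap N_Q$. Then $n_1\cdot Q$ lies in $K\cdot Q=(K\cap\bar N_Q)\cdot Q$, so $n_1\in K$. If $Q_1=Q*P'$, then $n_2n_3\in Q_1$, and we are done.

Suppose that $Q_1=Q*P$. By \eqref{eq:proj},
\[
nN_{Q_1}\cdot P=n_1n_2(N_Q\cap\bar N)\cdot P.
\]
This set meets $K\cdot P=(K\cap\bar N)\cdot P$, and we know that $n_1\in K$ and $n_2\in\bar N$. Hence $n_2n_4\in K$ for some $n_4\in N_Q$. The Iwahori factorisation with respect to $Q$ gives $n_2\in K$. So $n\cdot Q_1=n_1n_2\cdot Q_1\in K\cdot Q_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign}]
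The map $f\mapsto f(\,\cdot\,\dot w)$ identifies $i_P\sigma$ with $i_{w\cdot P}\sigma^w$, and similarly for $\bar P$. Conjugation by $\dot w$ preserves our Haar measures, so these maps identify $\gamma_P$ with $\gamma_{w\cdot P}$. We may therefore assume that $M'=M$ and $w=1$.

\emph{Step 1: negligible vectors.} Choose $a\in A_M$ such that $a^{-1}w(a)\notin M^\circ$ for all $w\ne1$ in $W(M,M)$, where $w(a)=\dot wa\dot w^{-1}$. For an additive functor $\Phi:\Cusp(M)\to\Rep(M)$, define an operator on $\Phi(\sigma)$ by
\[
u=\prod_{w\ne1}\big(\Phi(\sigma(a))-w(a)\big),
\]
where $w(a)$ acts through the action of $M$ on $\Phi(\sigma)$. This operator commutes with natural transformations. It is zero on $\sigma^w$ for $w\ne1$. For the identity functor it is injective on $\tilde\sigma$. Call a vector \emph{negligible} if a power of $u$ kills it.

Fix $s\in\sigma$ and put $V=i_P\sigma$. Take $K$ so small that $K\cap M$ fixes $s$, that the sets $K\cdot Q_1$ for $Q_1\in\cP(M)$ are disjoint, and that Lemma \ref{lem:wall} holds for every wall on our segment. Let $f\in i_P\sigma$ be the $K$-invariant function supported on $K\cdot P$ with $f(1)=s$. Define $\bar f\in i_{\bar P}\sigma$ in the same way. For a compact open set $E\subseteq\cX$, let $1_Ef$ be the section of $\cV$ which is given by $f$ on $E$ and is zero elsewhere. For $Q_1\in\cP(M)$, let $c(Q_1)$ be the class of $1_{K\cdot Q_1}f$ in $r_{P'}\sD V$.

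\emph{Step 2: one wall.} Let $Q$ be a wall on the segment. We claim that
\begin{equation}\label{eq:cross}
o(Q*P)\,c(Q*P)-o(Q*P')\,c(Q*P')\quad\text{is negligible.}
\end{equation}
Put $E=Z\setminus\big(K\cdot(Q*P)\cup K\cdot(Q*P')\big)$. Then
\[
\partial(1_{K\cdot Q}f)=[Q*P:Q]\,1_{K\cdot(Q*P)}f+[Q*P':Q]\,1_{K\cdot(Q*P')}f+\rho,
\]
where $\rho$ agrees with $1_Ef$ up to a sign on each conjugacy class. By \eqref{eq:o}, it suffices to show that the class of $\rho$ in $r_{P'}\sA^d(V)$ is negligible.

Let $\cG\subseteq\cV$ be the subsheaf generated by the $P'$-translates of the sections $1_Ef'$, where $f'\in V$ is any function supported on $K\cdot P$. It is stable under the endomorphism induced by $\sigma(a)$, and $\rho$ is one of its sections. Apply the geometric lemma to $\Gamma(\cG)_{N'}\subseteq\sA^d(V)_{N'}$. The orbit of a semistandard $Q_1\notin\cP(M)$ of corank $d$ contributes nothing, because $\crk(Q_1*P')>d$ and $V\in\cC_d$. The remaining graded pieces are the stalks $\cG_{Q_1}\subseteq r_{Q_1}V$ with $Q_1\in\cP(M)$.

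Such a stalk is spanned by $M$-translates of the classes of functions $n^{-1}f'$, where $n\in N'$ and $n\cdot Q_1\in E$. By Lemma \ref{lem:wall}, the supports of these functions miss the orbit $N_{Q_1}\cdot P=Q_1\cdot P$. So they all lie in a $Q_1$-stable open set which does not contain $P$. The $N_{Q_1}$-coinvariants of the functions on this open set are filtered by representations $\sigma^w$ with $w\ne1$. Hence a power of $u$ kills each $\cG_{Q_1}$, and therefore a power of $u$ kills $\Gamma(\cG)_{N'}$. This proves \eqref{eq:cross}.

\emph{Step 3: the two ends.} Adding \eqref{eq:cross} along the segment shows that
\[
o(\bar P')\,c(\bar P')-o(\bar P)\,c(\bar P)
\]
is negligible. Let $\kappa=\vol(K\cap N')=\vol(K\cap\bar N)$, and write square brackets for classes in Jacquet modules.

As an element of $i_{\bar P'}r_{\bar P'}V$, the section $1_{K\cdot\bar P'}f$ is $K$-invariant with value $[f]$ at $1$. Thus $c(\bar P')=\kappa\,\beta_{P'}[f]$. As an element of $i_{\bar P}r_{\bar P}V$, the section $1_{K\cdot\bar P}f$ is $K$-invariant with value $[f]=\kappa\,\eta_P(s)$ at $1$. Thus $c(\bar P)=\kappa\,r_{P'}(\gamma_P)[\bar f]$. By \eqref{eq:psi}, the vector
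\[
\psi_{P',P}[\bar f]-o(\bar P')o(\bar P)\,[f]\ \in\ r_{\bar P'}i_P\sigma
\]
is negligible.

For small $K$, both $[\bar f]\in r_{P'}i_{\bar P}\sigma$ and $[f]\in r_{\bar P'}i_P\sigma$ lie in step $m(P',\bar P)=m(\bar P',P)$ of the filtration, by semicontinuity. Their components at $w=1$ are $\vol(K\cap N'\cap N)\,s$ and $\vol(K\cap\bar N'\cap\bar N)\,s$. The two volumes are equal, and are units in $R$. So if $\psi_1$ is the diagonal entry at $1$, a power of $u$ kills $\psi_1(s)-o(\bar P')o(\bar P)s$. Applying this to $\tilde\sigma$, on which $u$ is injective, gives $\psi_1=o(\bar P')o(\bar P)$ on $\tilde\sigma$. By naturality the same holds on $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}\label{sec:proof2}
By Proposition \ref{prop:sign}, the endomorphism $\psi_{\bar P',P}\circ\psi_{P',\bar P}$ of $r_{P'}i_P$ has diagonal entries
\[
o(P')\,o(w\cdot\bar P)\;o(\bar P')\,o(w\cdot P)=\varepsilon(P')\,\varepsilon(P).
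\]
These do not depend on $w$. Since diagonal entries determine a natural transformation,
\begin{equation}\label{eq:square}
\psi_{\bar P',P}\circ\psi_{P',\bar P}=\varepsilon(P')\,\varepsilon(P).
\end{equation}
(If $M$ and $M'$ are not conjugate, the functor $r_{P'}i_P$ is zero on $\Cusp(M)$.) Define
\begin{align*}
b_{P'}&=\varepsilon(P')\,\beta_{P'}\circ\beta_{\bar P'}:\ r_{P'}\longrightarrow r_{\bar P'}\sD\longrightarrow r_{P'}\sD^2,\\
g_P&=\varepsilon(P)\,\sD(\gamma_P)\circ\gamma_{\bar P}:\ i_P\longrightarrow\sD i_{\bar P}\longrightarrow\sD^2i_P .
\end{align*}
Each $b_{P'}$ is an isomorphism of functors on $\cS_d$. Using \eqref{eq:psi} twice and the naturality of $\beta_{P'}$, we get
\begin{align*}
r_{P'}\big(\sD(\gamma_P)\circ\gamma_{\bar P}\big)&=r_{P'}\sD(\gamma_P)\circ\beta_{P'}\circ\psi_{P',\bar P}\\
&=\beta_{P'}\circ r_{\bar P'}(\gamma_P)\circ\psi_{P',\bar P}\\
&=\beta_{P'}\circ\beta_{\bar P'}\circ\psi_{\bar P',P}\circ\psi_{P',\bar P}.
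\end{align*}
By \eqref{eq:square}, this says that $r_{P'}(g_P)=b_{P'}$ for all $P$ and $P'$.

Call $V\in\cS_d$ \emph{good} if there is a morphism $\theta_V:V\to\sD^2V$ in $\cS_d$ with $r_{P'}(\theta_V)=b_{P'}$ for all $P'$. The functors $r_{P'}$ are exact and jointly faithful. So $\theta_V$ is unique, it is an isomorphism, and it commutes with all morphisms between good objects. Since $\sD$ is exact on $\cS_d$, the good objects are closed under finite sums and kernels.

We have just shown that the objects of $\cJ_d$ are good. Applying Lemma \ref{lem:basic}(3) twice, every object of $\cS_d$ is the kernel of a morphism between finite sums of these. Hence every object is good, and $\theta$ is an isomorphism $\mathrm{Id}\to\sD^2$. \qed

\section{Perversity}\label{sec:4}

\subsection{Definition and prior results}
We use the following case of the definition of Chuang and Rouquier \cite{ChR}.

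\begin{Definition}
An autoequivalence $\Phi$ of $D^b(\Rep(G))$ is \emph{perverse} with respect to $(\cC_d)$, with perversity $d\mapsto e(d)$, if for every $d$:
\begin{enumerate}
\item $\Phi(\cT_d)=\cT_d$;
\item $\Phi[-e(d)]$ induces a t-exact autoequivalence of $\cT_d/\cT_{d-1}$.
\end{enumerate}
\end{Definition}

The heart of $\cT_d/\cT_{d-1}$ is $\cS_d$. We need one further input.

\begin{Theorem}[Corollary 1.3 in \cite{DHKM}]\label{thm:DHKM}
For any $\mathbb Z[1/p]$-algebra $R$, unnormalised induction from $P$ is left adjoint to the unnormalised Jacquet functor of $\bar P$ twisted by the modulus character of $P$. In normalised terms, $i_P$ is left adjoint to $r_{\bar P}$.
\end{Theorem}

It follows that $i_Pr_P$ has the exact right adjoint $i_Pr_{\bar P}$. Taking right adjoints of the terms and differentials of $\sA$ gives a bounded complex of exact functors
\[
\sB=\Big(\cdots\longrightarrow\bigoplus_{\crk P=1}i_Pr_{\bar P}\longrightarrow\mathrm{Id}\Big).
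\]
It is right adjoint to $\sA$ on complexes, and hence on $D^b(\Rep(G))$. By Lemma \ref{lem:basic}(1), it preserves each $\cT_d$.

\subsection{Proof of Theorem \ref{thm:1}}
We begin with induced representations. Let $\crk P=d$ and $\sigma\in\Cusp(M)$. Let $\mu:\sA(i_{\bar P}\sigma)\to i_P\sigma[-d]$ be the morphism adjoint to
\[
r_P\sA(i_{\bar P}\sigma)\cong r_{\bar P}i_{\bar P}\sigma[-d]\longrightarrow\sigma[-d],
\]
where the first map is \eqref{eq:top} and the second is the counit.

\begin{Lemma}\label{lem:mu}
The morphism $\mu$ is an isomorphism. For $X\in\cT_d$ and $Y\in\cJ_d$, the map $\Hom(X,Y)\to\Hom(\sA X,\sA Y)$ is bijective.
\end{Lemma}

\begin{proof}
Let $Y=i_{\bar P}\sigma$. By Frobenius reciprocity and the naturality of \eqref{eq:top}, the composition
\[
\Hom(X,Y)\longrightarrow\Hom(\sA X,\sA Y)\xrightarrow{\ \mu\ }\Hom(\sA X,i_P\sigma[-d])
\]
is the bijection $\Hom(r_{\bar P}X,\sigma)\cong\Hom(r_P\sA X,\sigma[-d])$. So the second statement follows from the first.

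Frobenius reciprocity descends to $\cS_d$. The same reasoning therefore shows that
\[
\Hom_{\cS_d}(V,Y)\longrightarrow\Hom_{\cS_d}(\sD V,\sD Y)\xrightarrow{\ H^d(\mu)\ }\Hom_{\cS_d}(\sD V,i_P\sigma)
\]
is bijective for all $V\in\cS_d$. By Theorem \ref{thm:2}, $\sD$ is an equivalence. By Yoneda's lemma, $H^d(\mu)$ is then an isomorphism in $\cS_d$. With Corollary \ref{cor:top}, this shows that the cone $C$ of $\mu$ lies in $\cT_{d-1}$.

On the other hand, $C$ lies in the triangulated subcategory generated by $\cJ_d$, by Lemma \ref{lem:basic}(2). Frobenius reciprocity shows that there are no nonzero maps from $\cT_{d-1}$ to this subcategory. Hence $C=0$.
\end{proof}

\emph{Full faithfulness.} For $V\in\Rep(G)$, let $C(V)$ be the cone of the unit $V\to\sB\sA V$. This is a bounded complex of exact functors of $V$, and it takes $\cC_d$ into $\cT_d$. If $Y\in\cJ_d$, then Lemma \ref{lem:mu} gives $\Hom(X,C(Y))=0$ for all $X\in\cT_d$. Taking $X=C(Y)$ shows that $C(Y)$ is acyclic.

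We show by induction on $d$ that $C(V)$ is acyclic for all $V\in\cC_d$. Lemma \ref{lem:basic}(3) gives an exact sequence
\[
0\to V_1\to V\to Y\to V_2\to0,
\]
where $V_1\in\cC_{d-1}$, $V_2\in\cC_d$, and $Y$ is a finite sum of objects of $\cJ_d$. Both $C(V_1)$ and $C(Y)$ are acyclic, so $H^kC(V)\cong H^{k-1}C(V_2)$. We repeat this with $V_2$ in place of $V$. The degree eventually falls below the range in which $C$ has terms, so $H^kC(V)=0$. Thus the unit is an isomorphism on $D^b(\Rep(G))$, and $\sA$ is fully faithful.

\emph{Essential surjectivity.} The essential image $\sA(\cT_d)$ is now a triangulated subcategory of $\cT_d$. By induction it contains $\cT_{d-1}$. By Corollary \ref{cor:top} it then contains $\sD V$ for every $V\in\cC_d$. By Theorem \ref{thm:2}, each $V\in\cC_d$ is linked to $\sD(\sD V)$ by morphisms whose kernels and cokernels lie in $\cC_{d-1}$. So $\sA(\cT_d)$ contains $\cC_d$, and equals $\cT_d$.

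Taking $d$ large shows that $\sA$ is an equivalence. We have also proved the first condition for perversity, and the second is Corollary \ref{cor:top}. \qed

\subsection{Removing the square root}\label{sec:sqrt}
Now let $R$ be arbitrary, and put $R'=R[t]/(t^2-q)$. The complexes $\sA$ and $\sB$, the adjunction between them, and the categories $\cC_d$ can be defined with unnormalised functors. They are compatible with restriction of scalars from $R'$ to $R$.

Any $V\in\Rep(G)$ is a direct summand of $V'=V\otimes_RR'=V\oplus Vt$. So the unit and counit are quasi-isomorphisms on $V$. For the same reason, if $V\in\cC_d$ then $H^k(\sA(V))\in\cC_{d-1}$ for $k\ne d$. Since $\sA$ and $\sB$ both preserve $\cT_d$, this proves Theorem \ref{thm:1} over $R$.

As a map of $R$-modules $V_{N'}\to(\sD^2V)_{N'}$, the isomorphism $b_{P'}$ is defined by integrating sections, and does not involve $\sqrt q$. It is natural for $R[G]$-linear maps. Let $\theta_V$ be the component $V\to\sD^2V$ of $\theta_{V'}$. It induces $b_{P'}$ on $N'$-coinvariants. As in Section \ref{sec:proof2}, it is therefore a natural isomorphism in $\cS_d$. This proves Theorem \ref{thm:2} over $R$.

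\section{Applications}\label{sec:5}

Whenever $i_P$ or $r_P$ appears on its own in a statement below, we again assume that $\sqrt q\in R$.

\subsection{Induced representations}

\begin{Corollary}\label{cor:ind}
If $\crk P=d$, there are isomorphisms of functors on bounded derived categories
\[
r_P\,\sA\cong\sA_M\,r_{\bar P}[-d],\qquad \sA\,i_{\bar P}\cong i_P\,\sA_M[-d].
\]
If also $\crk P'=d$, then for $\sigma\in\Cusp(M)$ and $\sigma'\in\Cusp(M')$ there are isomorphisms
\[
\Ext^\bullet_G(i_{\bar P}\sigma,\,i_{\bar P'}\sigma')\cong\Ext^\bullet_G(i_P\sigma,\,i_{P'}\sigma')
\]
compatible with Yoneda products.
\end{Corollary}

\begin{proof}
The first isomorphism is Proposition \ref{prop:jacquet}. Taking right adjoints, and using Theorem \ref{thm:1} for $G$ and for $M$, gives $\sA^{-1}i_P\cong i_{\bar P}\sA_M^{-1}[d]$. This is equivalent to the second. For the last statement apply $\sA$, and note that $\sA_M(\sigma)=\sigma$.
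\end{proof}

\subsection{Irreducible representations}
The next statement extends the theorem of Vign\'eras recalled in the introduction to all $G$ and $R$.

\begin{Corollary}\label{cor:irr}
Let $\pi$ be irreducible of cuspidal depth $d$. Then $H^d(\sA(\pi))$ has a unique irreducible quotient $\pi^*$, and the kernel of the quotient map lies in $\cC_{d-1}$. We have $d(\pi^*)=d$ and $\pi^{**}\cong\pi$.
\end{Corollary}

\begin{proof}
The object $\pi$ is simple in $\cS_d$, so $\sD\pi$ is too. Hence a subrepresentation $U\subseteq\sD\pi$ satisfies $U\in\cC_{d-1}$ or $\sD\pi/U\in\cC_{d-1}$. Now $\sD\pi$ is a quotient of $\sA^d(\pi)$, which has no nonzero map to an object of $\cC_{d-1}$ by Theorem \ref{thm:DHKM}. So every proper subrepresentation lies in $\cC_{d-1}$, and so does the sum of them all. The quotient by this sum is $\pi^*$.

By Theorem \ref{thm:2}, $\pi^{**}$ and $\pi$ are isomorphic in $\cS_d$. Both are irreducible and neither lies in $\cC_{d-1}$, so they are isomorphic in $\Rep(G)$.
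\end{proof}

For $\crk P=d$ we have $r_P\pi^*\cong r_{\bar P}\pi$. So $\pi$ embeds in $i_{\bar P}\sigma$ if and only if $\pi^*$ embeds in $i_P\sigma$. In particular, $\pi$ and $\pi^*$ have the same cuspidal support.

\subsection{When the duality is exact}
For $R=\mathbb C$, the Bernstein decomposition \cite{Ber} writes $\Rep(G)$ as a product of categories $\Rep^d(G)$, according to the corank $d$ of the cuspidal support. Aubert duality is the functor given by $H^d\circ\sA$ on $\Rep^d(G)$.

\begin{Corollary}\label{cor:C}
On the category of all smooth complex representations of $G$, the square of Aubert duality is isomorphic to the identity functor.
\end{Corollary}

\begin{proof}
The terms of $\sA$ preserve $\Rep^d(G)$, and the quotient functor $\Rep^d(G)\to\cS_d$ is an equivalence. Now apply Theorem \ref{thm:2}.
\end{proof}

Finally, we determine when the modular theory behaves like the complex one. Let $R$ be an algebraically closed field. Then $i_P\sigma$ has finite length for irreducible $\sigma$, and every irreducible $\pi$ embeds in some $i_P\sigma$ with $\sigma$ irreducible cuspidal \cite[Chapter II]{V1}. For any such embedding $d(\pi)=\crk P$, by Frobenius reciprocity and Lemma \ref{lem:basic}(2).

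\begin{Corollary}\label{cor:criterion}
For an algebraically closed field $R$, the following are equivalent.
\begin{enumerate}
\item $\sA$ takes each irreducible representation to a shift of an irreducible representation.
\item The same holds for $\sA^n$, for some $n\ge1$.
\item For every $P$ and every irreducible $\sigma\in\Cusp(M)$, all composition factors of $i_P\sigma$ have cuspidal depth $\crk P$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Clearly (1) implies (2). Assume (2). By Theorem \ref{thm:1} and Corollary \ref{cor:irr}, we have $\sA^{2n}\pi\cong\pi[-2n\,d(\pi)]$ for every irreducible $\pi$. Since $\sA$ is an equivalence,
\[
\Ext^1(\pi,\pi')\cong\Ext^{1+2nk(d(\pi)-d(\pi'))}(\pi,\pi')\qquad\text{for all }k\in\mathbb Z .
\]
If $d(\pi)\ne d(\pi')$, the degree on the right can be made negative, so $\Ext^1(\pi,\pi')=0$. Every representation of finite length therefore splits according to the cuspidal depths of its composition factors. All irreducible subrepresentations of $i_P\sigma$ have cuspidal depth $\crk P$, which gives (3).

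Assume (3), and let $\pi\subseteq i_P\sigma$ with $\sigma$ irreducible cuspidal and $\crk P=d$. The terms of $\sA(\pi)$ embed in those of $\sA(i_P\sigma)$. The latter are filtered by representations induced from conjugates of $\sigma$. So no term of $\sA(\pi)$ has a nonzero subquotient in $\cC_{d-1}$. Corollaries \ref{cor:top} and \ref{cor:irr} now give $\sA(\pi)\cong\pi^*[-d]$.
\end{proof}

\begin{thebibliography}{DHKM}

\bibitem[Aub]{Aub} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. \textbf{347} (1995), 2179--2189; erratum, \textbf{348} (1996), 4687--4690.

\bibitem[Ban]{Ban} D. Ban, \emph{The Aubert involution and R-groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem[Ber]{Ber} J. Bernstein, \emph{Le ``centre'' de Bernstein} (edited by P. Deligne), in Representations of reductive groups over a local field, Hermann, 1984, 1--32.

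\bibitem[BBK]{BBK} J. Bernstein, R. Bezrukavnikov and D. Kazhdan, \emph{Deligne--Lusztig duality and wonderful compactification}, Selecta Math. \textbf{24} (2018); arXiv:1701.07329.

\bibitem[BZ]{BZ} J. Bernstein and A. Zelevinsky, \emph{Induced representations of reductive $\mathfrak p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 441--472.

\bibitem[CaR]{CaR} M. Cabanes and J. Rickard, \emph{Alvis--Curtis duality as an equivalence of derived categories}, in Modular representation theory of finite groups, de Gruyter, 2001.

\bibitem[CK]{CK} Y. Cheng and T. Kaletha, \emph{The Aubert and Bernstein involutions for disconnected groups}, arXiv:2607.10660.

\bibitem[ChR]{ChR} J. Chuang and R. Rouquier, \emph{Perverse equivalences}, preprint.

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. \textbf{37} (2024); arXiv:2203.04929.

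\bibitem[DJ]{DJ} O. Dudas and N. Jacon, \emph{Alvis--Curtis duality for finite general linear groups and a generalized Mullineux involution}, SIGMA \textbf{14} (2018); arXiv:1706.04743.

\bibitem[MS]{MS} A. M\'inguez and V. S\'echerre, \emph{L'involution de Zelevinski modulo $\ell$}, Represent. Theory \textbf{19} (2015), 236--262.

\bibitem[MP]{MP} A. Moy and G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996), 98--121.

\bibitem[SS]{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997), 97--191.

\bibitem[V1]{V1} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\ne p$}, Progress in Mathematics 137, Birkh\"auser, 1996.

\bibitem[V2]{V2} M.-F. Vign\'eras, \emph{Cohomology of sheaves on the building and $R$-representations}, Invent. Math. \textbf{127} (1997), 349--373.

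\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

\bibitem[Ze]{Ze} A. Zelevinsky, \emph{Induced representations of reductive $\mathfrak p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980), 165--210.

\end{thebibliography}

\end{document}
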